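\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\E{\mathbb E}
\def\eps{\varepsilon}
\def\B{\mathcal B}
\def\Sp{\mathcal S}
\def\M{\mathcal M}
\def\LL{\mathcal L}
\def\HH{\mathcal H}
\def\one{\mathbf 1}
\def\re{\operatorname{Re}}

\title{Means over balls and spheres in infinite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{28C20, 28A15, 42B25}
\keywords{Gaussian measures, density theorem, surface measures, spherical means, traces}

\begin{document}

\begin{abstract}
We prove that a Gaussian measure on a Hilbert space satisfies the Lebesgue density theorem if and only if its covariance has a bounded number of eigenvalues in each dyadic interval. The same condition characterizes the almost everywhere convergence of the surface means of $L^p$ functions, $p>1$, over small spheres, and the existence of Lebesgue points of Sobolev functions quasi everywhere.
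\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\mu$ is a centered Gaussian measure on an infinite dimensional separable real Hilbert space $X$. Its covariance $Q$ is one to one, with eigenvalues $\lambda_1\geq\l_2\geq\dots>0$.

We will determine for which $Q$ a function can be recovered from its means over small balls, and from its means with respect to the surface measures of small spheres.

In $\R^n$, means over balls are used to define precise representatives, traces and measure theoretic boundaries. The infinite dimensional theory has had to do without them. The surface measures of Airault and Malliavin \cite{AM}, of Feyel and de La Pradelle \cite{FP}, and of Da Prato, Lunardi and Tubaro \cite{DLT} make no use of the balls of $X$. Traces on level surfaces are defined by approximation \cite{CL,DLT}, and points of density are defined through the Ornstein--Uhlenbeck semigroup \cite{AF,AFR}.

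There is a known obstruction. Preiss found Gaussian measures for which the Vitali covering theorem fails \cite{P79}, and then for which the density theorem itself fails \cite{P81}. The failure of the density theorem can even be uniform \cite{PRT}, and Ti\v{s}er showed that the Vitali theorem fails for every infinite dimensional Gaussian measure \cite{T03}.

Two positive results are closest to ours. Preiss and Ti\v{s}er \cite{PT} proved that if $\lambda_{j+1}\leq q\lambda_j$ for some $q<1$, then the means of an integrable function over small balls converge to it \emph{in measure}. Ti\v{s}er \cite{T88} obtained convergence \emph{almost everywhere}, for functions in $L^p$ with $p>1$, under the much stronger assumption $\lambda_{j+1}\leq j^{-\alpha}\lambda_j$ with $\alpha>5/2$. To our knowledge, it has remained open since then where the boundary between the positive and the negative results lies, and in particular whether the density theorem holds for $\lambda_j=2^{-j}$.

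We show that the exact condition is
\begin{equation}\label{L}
\text{there is $N\in\N$ such that}\quad \lambda_{j+N}\leq \tfrac12\lambda_j\quad\text{for every $j\in\N$}.
\end{equation}
Equivalently, the number of eigenvalues in $[t,2t]$ is bounded independently of $t>0$. Let $\B_rf(x)$ be the mean of $f$ over the ball $B(x,r)$ with respect to $\mu$, and let $\Sp_rf(x)$ be its mean over the sphere $\partial B(x,r)$ with respect to the surface measure of \cite{DLT}. We prove that \eqref{L} is equivalent to the density theorem: for every Borel set $E$,
\begin{equation}\label{density}
\lim_{r\to0}\frac{\mu(E\cap B(x,r))}{\mu(B(x,r))}=\one_E(x),\qquad\mu\text{-a.e. }x.
\end{equation}
It is also equivalent to each of the following statements:
\begin{align}
\lim_{r\to0}\B_r(|f-f(x)|)(x)&=0\quad\mu\text{-a.e.,} &&\text{for all } p>1,\ f\in L^p(X,\mu);\label{balls}\\
\lim_{r\to0}\Sp_r(|f-f(x)|)(x)&=0\quad\mu\text{-a.e.,} &&\text{for all } p>1\text{ and all Borel } f\in L^p(X,\mu);\label{spheres}\\
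\lim_{r\to0}\B_r(|f-\tilde f(x)|)(x)&=0\quad C_p\text{-q.e.,} &&\text{for all } p>1,\ f\in W^{1,p}(X,\mu).\label{qe}
\end{align}
Here $\tilde f$ is a quasicontinuous version of $f$, and ``$C_p$-q.e.'' means outside a set of null Gaussian capacity. Thus all four statements are true for $\lambda_j=q^j$. They are all false for $\lambda_j=\exp(-j^\alpha)$ with $0<\alpha<1$, and for the Wiener measure on $L^2(0,1)$.

Statement \eqref{spheres} is an infinite dimensional counterpart of Stein's theorem on spherical means \cite{S76}. Statement \eqref{qe} implies that the traces of \cite{DLT} are pointwise limits of means over balls, on \emph{every} level surface. We are not aware of earlier results of either kind for any infinite dimensional Gaussian measure. The case $p=1$ of \eqref{balls} is not decided here.

The proof uses no covering argument. We average against the kernels $e^{-\zeta\|x-y\|^2/2}$, with complex $\zeta$, and we recover balls and spheres by Fourier inversion at a saddle point that depends on the center. The normalized averages do not form a semigroup and do not preserve $\mu$. Under \eqref{L} they are close enough to a symmetric Markov semigroup to satisfy a maximal inequality in a sector, and this makes the dependence on the center harmless.

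Several of these ideas have finite dimensional precedents. Means over balls were compared with a semigroup by Stein and Str\"omberg \cite{SS}. Our square function argument follows the pattern of \cite{S76,Bo,DR}, and maximal inequalities in sectors go back to \cite{S70,Co}. A saddle point representation of discrete balls and spheres was used by Niksi\'nski and Wr\'obel \cite{NW}. The necessity of \eqref{L} comes from large blocks of comparable eigenvalues, which are also the source of the known counterexamples; see \cite{P81,PRT}, and \cite{CS} for the related growth of Gaussian maximal operators with the dimension.

\section{Notation and preliminaries}

Let $\{e_j\}$ be an orthonormal basis of $X$ with $Qe_j=\lambda_je_j$. The normalized coordinates of two points $x,y\in X$ are always written
$$\xi_j=\langle x,e_j\rangle/\sqrt{\lambda_j},\qquad \eta_j=\langle y,e_j\rangle/\sqrt{\lambda_j}.$$
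Under $\mu$ the $\xi_j$ are independent standard Gaussian variables. We denote by $\gamma_1,\gamma_2,\dots$ an auxiliary sequence of such variables, and by $\E$ the expectation with respect to it. The norm of $L^p(X,\mu)$ is $\|\cdot\|_p$, and $p'=p/(p-1)$. Functions may be complex valued. A cylindrical function is a $C_b^\infty$ function of finitely many coordinates, and $BUC(X)$ is the space of bounded uniformly continuous functions.

The vectors $v_j=\sqrt{\lambda_j}e_j$ form an orthonormal basis of the Cameron--Martin space $H$. We set $D_j=\partial/\partial\xi_j$ and $D_Hf=\sum_j(D_jf)v_j$. For $1<p<\infty$, $W^{1,p}(X,\mu)$ is the completion of the cylindrical functions in the norm $\|f\|_{1,p}=\|f\|_p+\||D_Hf|_H\|_p$. The capacity of an open set $O$ is
$$C_p(O)=\inf\{\|g\|_{1,p}:\ g\geq1\ \ \mu\text{-a.e. in }O\},$$
and that of an arbitrary set is the infimum over its open neighborhoods. It is countably subadditive, and sets of null capacity are $\mu$-negligible. Every $f\in W^{1,p}(X,\mu)$ has a quasicontinuous version $\tilde f$. Any sequence of cylindrical functions that converges to $f$ in $W^{1,p}(X,\mu)$ has a subsequence that converges to $\tilde f$, $C_p$-q.e. See \cite[\S 5.9]{Boga}.

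We need the following results of \cite[Sect.~3]{DLT}.

\begin{Theorem}\label{DLT}
Let $1<p<\infty$, and let $G$ be a quasicontinuous version of an element of $W^{1,p'}(X,\mu)$ such that $D_HG/|D_HG|_H^2\in W^{1,p'}(X,\mu;H)$. There are finite Borel measures $\sigma^G_t$, $t\in\R$, such that for every $f\in BUC(X)$ the function $t\mapsto\int f\,d\sigma_t^G$ is a continuous density of $(f\mu)\circ G^{-1}$. These measures vanish on the Borel sets of null $C_p$ capacity. The trace on $G^{-1}(t)$ of any $f\in W^{1,p}(X,\mu)$ coincides $\sigma_t^G$-a.e. with $\tilde f$.
\end{Theorem}

The theorem applies to $G_x(y)=\|y-x\|^2$ for each $x\in X$. Indeed $G_x\in W^{2,q}(X,\mu)$ for every $q$, and $|D_HG_x|_H^2=4\sum_j\lambda_j^2(\eta_j-\xi_j)^2$ has negative moments of all orders. For $r>0$ the measure $\sigma^{G_x}_{r^2}$ is carried by $\partial B(x,r)$, and it is not zero (\cite[Lemma 3.9]{DLT}). We set
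$$\B_rf(x)=\frac1{\mu(B(x,r))}\int_{B(x,r)}f\,d\mu,\qquad \Sp_rf(x)=\frac{1}{\sigma_{r^2}^{G_x}(X)}\int f\,d\sigma^{G_x}_{r^2}.$$
By a monotone class argument, for every Borel $f\geq0$,
\begin{equation}\label{polar}
\int_{B(x,r)}f\,d\mu=\int_0^{r^2}\Big(\int f\,d\sigma_t^{G_x}\Big)dt .
\end{equation}

For a sequence $\rho=(\rho_j)$ in $[0,1]$, the Mehler operator is $M_\rho f(x)=\E f(x')$, where $x'$ has coordinates $\rho_j\xi_j+(1-\rho_j^2)^{1/2}\gamma_j$. It is a symmetric Markov operator, and $M_\rho M_{\rho'}=M_{\rho\rho'}$. Suppose that each $\rho_j(z)$ is an increasing function of $z>0$. For $z_1>z_2>\dots$ we can then write $M_{\rho(z_i)}=T_1\cdots T_iT_i\cdots T_1$ with Mehler operators $T_i$. Rota's maximal theorem for such products \cite{Rota} gives
\begin{equation}\label{rota}
\big\|\sup\nolimits_{z>0}M_{\rho(z)}|f|\big\|_s\leq s'\|f\|_s,\qquad 1<s<\infty,
\end{equation}
the supremum being taken in the lattice sense.

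The choice $\rho_j=e^{-t/\lambda_j}$ gives a symmetric Markov semigroup $P_t=e^{-t\LL}$. The operator $\LL$ is diagonal in the Hermite basis, its kernel consists of the constants, and
$$\|\LL^{1/2}f\|_2^2=\sum_j\lambda_j^{-1}\|D_jf\|_2^2 .$$
The domain of $\LL^{1/2}$ is the set of $f\in L^2(X,\mu)$ for which the right hand side is finite, and the cylindrical functions are a core. Set $\psi_t=t\LL P_t$ and $\HH=L^2((0,\infty),dt/t)$. By Stein's maximal and Littlewood--Paley theorems \cite[Ch.~III, IV]{S70},
\begin{equation}\label{stein}
\big\|\sup\nolimits_{t>0}|P_tf|\big\|_q+\big\|(\psi_tf)_{t>0}\big\|_{L^q(X,\mu;\HH)}\leq C_q\|f\|_q,\qquad1<q<\infty.
\end{equation}
We also use Stein's interpolation theorem for analytic families of operators \cite{S56}.

For $z>0$ we use the notation
$$w_j=z\lambda_j,\qquad a_j=\frac{w_j}{1+w_j},\qquad b_j=a_j(1-a_j)=\frac{w_j}{(1+w_j)^2},\qquad n=n(z)=\#\{j:\ w_j\geq1\},$$
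$$U=U(x,y)=\frac z2\|x-y\|^2=\frac12\sum_jw_j(\xi_j-\eta_j)^2,\qquad\Gamma(x)=\sum_jb_j\xi_j^2 .$$
Note that $b_j\leq\min\{w_j,1/w_j,1/4\}$. If \eqref{L} holds, each interval $(2^{l-1},2^l]$ contains at most $N$ of the $w_j$. Hence, for every $z>0$,
\begin{equation}\label{sum}
\sum_jb_j\leq\sum_j\min\{w_j,1/w_j\}\leq4N,\qquad\sum_ja_j\leq n+4N .
\end{equation}

\section{Differentiation along balls and spheres}

We assume \eqref{L} until \S\ref{necessity}. The definitions, Lemma \ref{local} and formulae \eqref{radius}, \eqref{ballformula} do not depend on it. The letter $C$ denotes constants that may depend on $N$ and on the exponents and angles involved, but not on $z$, $\theta$, $x$ or the functions.

\subsection{Boundedness of Gaussian means}

For $\re\zeta>0$ and $f\in L^1(X,\mu)$ we set
$$K_\zeta f(x)=\frac1{Z_\zeta(x)}\int_Xe^{-\zeta\|x-y\|^2/2}f(y)\,\mu(dy),$$
where
$$Z_\zeta(x)=\int_Xe^{-\zeta\|x-y\|^2/2}\mu(dy)=\prod_j(1+\zeta\lambda_j)^{-1/2}\exp\Big(-\frac{\zeta\lambda_j\xi_j^2}{2(1+\zeta\lambda_j)}\Big)\neq0 .$$
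The function $K_\zeta f(x)$ is defined at every $x$, it is continuous in $x$ and holomorphic in $\zeta$. If $f_k\to f$ in $L^1(X,\mu)$ then $K_\zeta f_k\to K_\zeta f$ pointwise. So, by Fatou's lemma, it is enough to prove the $L^p$ estimates below for cylindrical functions.

For real $\zeta=z$, the operator $K_z$ is a Markov kernel: $K_zf(x)=\E f(y)$, where
\begin{equation}\label{forward}
\eta_j=a_j\xi_j+\sqrt{1-a_j}\,\gamma_j .
\end{equation}
We apply $K_z$ also to functions of $(x,y)$, by integrating in $y$. For $\theta\in\R$ we set
\begin{equation}\label{osc}
K_{z,\theta}f=K_z(fe^{-i\theta U})=c_{z,\theta}\,K_{z(1+i\theta)}f,\qquad c_{z,\theta}=K_{z,\theta}1=Z_{z(1+i\theta)}/Z_z .
\end{equation}
Explicitly,
\begin{equation}\label{char}
c_{z,\theta}(x)=\prod_j(1+i\theta a_j)^{-1/2}\exp\Big(-\frac{i\theta b_j\xi_j^2}{2(1+i\theta a_j)}\Big),\qquad |c_{z,\theta}|\leq(1+\theta^2/4)^{-n/4},
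\end{equation}
the bound being due to the fact that $a_j\geq1/2$ for $j\leq n$.

\begin{Lemma}\label{L2}
For $|\arg\zeta|\leq\pi/4$, $z>0$ and $\theta\in\R$ we have
$$\|K_\zeta f\|_2\leq C\|f\|_2,\qquad \|K_{z,\theta}f\|_2\leq C(1+\theta^2)^{-n/4}\|f\|_2 .$$
\end{Lemma}

\begin{proof}
Both operators are tensor products of multiples of the one dimensional operators $T_{w,\alpha}$ of Lemma \ref{gauss} in the appendix, whose notation we use.

The $j$-th factor of $K_\zeta$ is $(1+w)^{1/2}T_{w,\alpha}$, with $w=\zeta\lambda_j=u+iv$ and $\alpha=w/(1+w)$. Since $|v|\leq u$, we have $|1+w|^2\leq(1+u)(1+2u)$, and therefore
$$\Lambda=-\frac14+\frac{(1+u)(1+2u)}{2|1+w|^2}\geq\frac14 .$$
So the square of the norm of this factor is at most $|1+w|/\max\{1,|w|\}\leq1+\min\{|w|,1/|w|\}$.

The $j$-th factor of $K_{z,\theta}$ is $(1+w_j)^{1/2}T_{w,\alpha}$, with $w=w_j(1+i\theta)$ and $\alpha=a_j$. Now $\Lambda=1/4+a_j/2$. The square of the norm is at most $1+w_j$ for $j>n$, and at most $(1+1/w_j)(1+\theta^2)^{-1/2}$ for $j\leq n$.

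In both cases we multiply over $j$ and use \eqref{sum}.
\end{proof}

The adjoint of $K_z$ in $L^2(X,\mu)$ is $K_z^*g(y)=\int e^{-U}Z_z(x)^{-1}g(x)\,\mu(dx)$. Completing the squares, we find
\begin{equation}\label{adjoint}
K_z^*g(y)=h(y)\,\E g(x),\qquad\text{where}\quad \xi_j=\frac{a_j}{1-b_j}\,\eta_j+\sqrt{\frac{1-a_j}{1-b_j}}\,\gamma_j ,
\end{equation}
and
\begin{equation}\label{h}
h(y)=\prod_j(1-b_j)^{-1/2}\exp\Big(-\frac{b_j\eta_j^2}{2(1-b_j)}\Big)\leq Ce^{-\Gamma(y)/2}.
\end{equation}
The inequality follows from \eqref{sum}. In particular $K_z$ is bounded in $L^1(X,\mu)$, uniformly in $z$. We apply $K_z^*$ to functions of $(x,y)$ by integrating in $x$. Note that $\int K_z^*g\,d\mu=\int g\,d\mu$.

\begin{Lemma}\label{adj}
For every bounded Borel function $g$ the following pointwise estimates hold.
\begin{itemize}
\item[(i)] $K_z^*(\Gamma^k)\leq C$ and $K_z^*(U^k)\leq C(1+n)^k$, for $k=1,2$.
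\item[(ii)] $\sum_jw_j^{-1}|D_jK_z^*g|^2\leq CK_z^*(|g|^2)$.
\item[(iii)] $|K_z^*g|^2\leq CM_{\rho(z)}(|g|^2)$, where $\rho_j(z)=a_j/\sqrt{1-b_j}$ is increasing in $z$.
\end{itemize}
\end{Lemma}

\begin{proof}
With $x$ as in \eqref{adjoint},
\begin{equation}\label{diff}
\sqrt{w_j}\,(\xi_j-\eta_j)=-\frac{(1-a_j)\sqrt{b_j}}{1-b_j}\,\eta_j+\sqrt{\frac{a_j}{1-b_j}}\,\gamma_j .
\end{equation}
Thus $U\leq C\Gamma(y)+C\sum a_j\gamma_j^2$, and similarly $\Gamma(x)\leq C\Gamma(y)+C\sum b_j\gamma_j^2$. Statement (i) follows from \eqref{sum} and \eqref{h}.

Differentiating $e^{-U}$ with respect to $\eta_j$ gives $w_j^{-1/2}D_jK_z^*g=h\,\E[\sqrt{w_j}(\xi_j-\eta_j)g(x)]$. By \eqref{diff} and Bessel's inequality for the orthonormal sequence $(\gamma_j)$, the sum in (ii) is at most $Ch^2(\Gamma(y)+1)\,\E|g(x)|^2$. Since $h(\Gamma+1)\leq C$, we get (ii).

Finally, $\rho_j^{-2}=1+(1-a_j)/a_j^2$ decreases as $z$ increases, and $1-\rho_j^2=(1-a_j)/(1-b_j)$. So the Gaussian law in \eqref{adjoint} is a translate of the one that defines $M_{\rho(z)}$ at $y$. The square of the length of the translation, in the Cameron--Martin norm of these laws, is
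$$d^2=\sum_j\frac{a_j^2(1-\sqrt{1-b_j})^2}{(1-b_j)(1-a_j)}\,\eta_j^2\leq\sum_j\frac{b_j}{1-b_j}\,\eta_j^2 ,$$
because $1-\sqrt{1-b_j}\leq b_j$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give $|\E g(x)|^2\leq e^{d^2}M_{\rho(z)}(|g|^2)(y)$. By \eqref{h}, $h^2e^{d^2}\leq\prod(1-b_j)^{-1}\leq C$.
\end{proof}

The next lemma says that $K_z$ behaves like $P_{1/z}$ at high and at low frequencies.

\begin{Lemma}\label{freq}
For $z>0$ and $f$ in the domain of $\LL^{1/2}$,
$$\|K_z\LL^{1/2}f\|_2\leq Cz^{1/2}\|f\|_2,\qquad\|K_zf-f\|_2\leq Cz^{-1/2}\|\LL^{1/2}f\|_2 .$$
\end{Lemma}

\begin{proof}
Integrating Lemma \ref{adj}(ii) gives $\|\LL^{1/2}K_z^*g\|_2^2\leq Cz\|g\|_2^2$. This is the dual of the first estimate.

For the second one, let $f$ and $g$ be real and cylindrical. Since $z\partial_za_j=b_j$, formula \eqref{forward} gives
$$z\partial_zK_zf=\sum_jb_j\Big(\xi_jK_zD_jf-\frac12K_zD_j^2f\Big).$$
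Passing to the adjoint and integrating by parts,
$$\int g\,z\partial_zK_zf\,d\mu=\sum_jb_j\int D_jf\,\Big(K_z^*(\xi_jg)-\frac12\eta_jK_z^*g+\frac12D_jK_z^*g\Big)\mu(dy).$$
By the Cauchy--Schwarz inequality, Lemma \ref{adj} and \eqref{h}, each of the sums
$$\sum_jb_j|K_z^*(\xi_jg)|^2\leq K_z^*(\Gamma)K_z^*(g^2),\qquad\sum_jb_j\eta_j^2|K_z^*g|^2\leq\Gamma hK_z^*(g^2),\qquad\sum_jb_j|D_jK_z^*g|^2$$
is at most $CK_z^*(g^2)$. Therefore
$$\|z\partial_zK_zf\|_2^2\leq C\sum_jb_j\|D_jf\|_2^2\leq Cz^{-1}\|\LL^{1/2}f\|_2^2 .$$
Now integrate over $(z,\infty)$, using that $K_zf\to f$ boundedly as $z\to\infty$.
\end{proof}

\subsection{A maximal inequality in a sector}

For $0\leq\phi\leq\pi/4$ we set
$$\M_\phi f(x)=\sup\{|K_\zeta f(x)|:\ \zeta\neq0,\ |\arg\zeta|\leq\phi\}.$$
This function of $x$ is lower semicontinuous.

\begin{Proposition}\label{sector}
For every $p\in(1,\infty)$ there is $\phi\in(0,\pi/4]$ such that $\|\M_\phi f\|_p\leq C\|f\|_p$ for all $f\in L^p(X,\mu)$.
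\end{Proposition}

\begin{proof}
We first show that
\begin{equation}\label{vector}
\|(K_zg_z)_{z>0}\|_{L^q(X,\mu;\HH)}\leq C\|(g_z)_{z>0}\|_{L^q(X,\mu;\HH)},\qquad1<q\leq2 .
\end{equation}
For $q=2$ this is clear. For $q<2$ let $s=(q'/2)'$, and let $0\leq v\in L^s(X,\mu)$. By Lemma \ref{adj}(iii) and the symmetry of $M_{\rho(z)}$,
$$\int_X\Big(\int_0^\infty|K_z^*g_z|^2\frac{dz}z\Big)v\,d\mu\leq C\int_X\Big(\int_0^\infty|g_z|^2\frac{dz}z\Big)\sup_zM_{\rho(z)}v\,d\mu .$$
By \eqref{rota} and H\"older's inequality, $(g_z)\mapsto(K_z^*g_z)$ is bounded in $L^{q'}(X,\mu;\HH)$. This is the dual of \eqref{vector}.

Now let $1<p\leq2$. For $u>0$ and complex $\omega$ with $|\re\omega|\leq\pi/4$, define an operator with values in $L^2(X,\mu;\HH)$ by
$$(T_{u,\omega}f)_z=\big(K_{ze^{i\omega}}-\one_{\{u>1\}}I\big)\psi_{u/z}f,\qquad z>0.$$
It depends analytically on $\omega$. We have $\int_0^t\psi_sf\,ds/s=f-P_tf$ and $\int_t^\infty\psi_sf\,ds/s=P_tf-\int f\,d\mu$. Since $K_\zeta1=1$, it follows that
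\begin{equation}\label{calderon}
K_{ze^{i\omega}}f-P_{1/z}f=\int_0^\infty(T_{u,\omega}f)_z\,\frac{du}u .
\end{equation}
Write $\|T\|_{(q)}$ for the norm of $T:L^q(X,\mu)\to L^q(X,\mu;\HH)$. For $\tau\in\R$ and $1<q\leq2$ we claim that
\begin{equation}\label{three}
\|T_{u,\omega}\|_{(2)}\leq C,\qquad\|T_{u,i\tau}\|_{(q)}\leq C,\qquad\|T_{u,i\tau}\|_{(2)}\leq Ce^{|\tau|/2}\min\{u,1/u\}^{1/2}.
\end{equation}
The first bound follows from Lemma \ref{L2} and \eqref{stein}. The second follows from \eqref{vector} and \eqref{stein}, because $ze^{-\tau}$ is real. For the third, set $t=u/z$. Lemma \ref{freq} gives
$$\|(T_{u,i\tau}f)_z\|_2\leq
\begin{cases}
C(ue^{-\tau})^{1/2}\|(t\LL)^{1/2}P_tf\|_2,&u\leq1,\\
C(ue^{-\tau})^{-1/2}\|(t\LL)^{3/2}P_tf\|_2,&u>1.
\end{cases}$$
We square, integrate with respect to $dz/z$, and use the spectral theorem.

Fix $q_1\in(1,p)$. Interpolating between the last two bounds in \eqref{three}, we find $C,\delta>0$ such that
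$$\|T_{u,i\tau}\|_{(q)}\leq Ce^{|\tau|/2}\min\{u,1/u\}^{2\delta},\qquad q_1\leq q\leq2 .$$
If $\phi>0$ is small and $\omega\in[-2\phi,2\phi]$, then $\vartheta=4|\omega|/\pi\leq1/2$, and $1/p=(1-\vartheta)/q+\vartheta/2$ for some $q\in[q_1,2]$. Stein's interpolation theorem, applied between the lines $\re\omega=0$ and $\re\omega=\pm\pi/4$, yields
$$\|T_{u,\omega}\|_{(p)}\leq C\min\{u,1/u\}^{\delta},\qquad\omega\in[-2\phi,2\phi].$$
By \eqref{calderon}, the function
$$g_\omega=\Big(\int_0^\infty|K_{ze^{i\omega}}f-P_{1/z}f|^2\frac{dz}z\Big)^{1/2}$$
satisfies $\|g_\omega\|_p\leq C\|f\|_p$ for these $\omega$. We apply the mean value property of $K_\zeta f(x)$, as a function of $\log\zeta$, on discs of radius $\phi$. It gives
$$\M_\phi f\leq C\sup_{t>0}|P_tf|+C\int_{-2\phi}^{2\phi}g_\omega\,d\omega ,$$
and the statement for $p\leq2$ follows from \eqref{stein}.

For $p>2$, let $\phi$ be the angle found for the exponent $2$. Given simple functions $z(x)>0$ and $\epsilon(x)\in[-1,1]$, consider the operators
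$$f\mapsto K_{z(x)\exp(i\epsilon(x)\omega)}f(x),\qquad0\leq\re\omega\leq\phi.$$
They are uniformly bounded in $L^2$, and they are contractions of $L^\infty$ when $\re\omega=0$. Interpolation bounds them in $L^p$ at $\omega=2\phi/p$, independently of $z(\cdot)$ and $\epsilon(\cdot)$. So $\M_{2\phi/p}$ is bounded in $L^p$.
\end{proof}

\subsection{Means over balls}

Fix $x\in X$ and $z>0$, and let $y$ be given by \eqref{forward}. For $I\subset\N$, the part of $U$ that comes from the indices in $I$ is
$$U_I=\frac12\sum_{j\in I}a_j\big(\gamma_j-\sqrt{1-a_j}\,\xi_j\big)^2 .$$
Its mean and variance are
$$\bar U_I=\frac12\sum_{j\in I}(a_j+b_j\xi_j^2),\qquad V_I=\sum_{j\in I}\Big(\frac12a_j^2+a_jb_j\xi_j^2\Big).$$
Let $n_I=\#\{j\in I:\ w_j\geq1\}$, so that $V_I\geq n_I/8$. We omit the index when $I=\N$. The point of the next local limit estimate is its uniformity in $x$.

\begin{Lemma}\label{local}
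We have $|c_{z,\theta}(x)|\leq e^{-\theta^2V/4}$ for $|\theta|\leq1$. There are absolute constants $n_0,C_0$ such that, if $n_I\geq n_0$, then $U_I$ has a continuous density $\Theta_I$ satisfying
$$\sup\Theta_I\leq C_0V_I^{-1/2},\qquad\Theta_I(\bar U_I+s)\geq\tfrac13V_I^{-1/2}\quad\text{for }|s|\leq1 .$$
\end{Lemma}

\begin{proof}
The function $c(\theta)=\E e^{-i\theta U_I}$ is the product in \eqref{char}, restricted to $j\in I$. Hence
$$|c(\theta)|=\prod_{j\in I}(1+\theta^2a_j^2)^{-1/4}\exp\Big(-\frac{\theta^2a_jb_j\xi_j^2}{2(1+\theta^2a_j^2)}\Big).$$
This is at most $e^{-\theta^2V_I/4}$ for $|\theta|\leq1$, and it decreases with $|\theta|$. So if $n_I\geq8$ and $|\theta|\geq1$,
$$|c(\theta)|\leq|c(1)|^{1/2}|c(\theta)|^{1/2}\leq e^{-V_I/8}(1+\theta^2/4)^{-1}.$$
Fourier inversion gives the continuity of $\Theta_I$ and the upper bound. It also gives
$$V_I^{1/2}\Theta_I(\bar U_I+s)=\frac1{2\pi}\int_\R e^{i\tau(\bar U_I+s)/\sqrt{V_I}}\,c(\tau/\sqrt{V_I})\,d\tau .$$
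The region $|\tau|>\sqrt{V_I}$ contributes $O(V_I^{1/2}e^{-V_I/8})$. In the remaining region the integrand is bounded by $e^{-\tau^2/4}$. Differentiating the factors of $c$, we find
$$|(\log c)'''|\leq\sum_{j\in I}(a_j^3+3a_j^2b_j\xi_j^2)\leq3V_I .$$
So for $|s|\leq1$ the integrand equals $\exp\big(-\tau^2/2+O((|\tau|+|\tau|^3)V_I^{-1/2})\big)$, with an absolute implied constant. The integral therefore tends to $(2\pi)^{-1/2}>1/3$ as $V_I\to\infty$, uniformly in all the other parameters.
\end{proof}

The radius that corresponds to $x$ and $z$ is defined by
\begin{equation}\label{radius}
R_x(z)^2=\frac{2\bar U}z=\sum_j\frac{\lambda_j}{1+z\lambda_j}+\sum_j\frac{\lambda_j\xi_j^2}{(1+z\lambda_j)^2}.
\end{equation}
It is continuous in $z$ and decreases to $0$ as $z\to\infty$. For $k\in\N$ let $r_k^2=\sum_j\lambda_j/(1+\lambda_j/\lambda_k)$. Then $R_x(1/\lambda_k)\geq r_k$ for all $x$. Consequently, \emph{for every $x\in X$ and $r\leq r_k$ there is $z$ such that $r=R_x(z)$ and $n(z)\geq k$}.

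Let $\chi(s)=e^s\one_{\{s\leq0\}}$. If $r=R_x(z)$, the measure $\chi(U-\bar U)K_z(x,dy)$ is a multiple of the restriction of $\mu$ to $B(x,r)$. If moreover $n(z)\geq n_0$, its mass is at least $(1-e^{-1})/(3\sqrt V)\geq1/(5\sqrt V)$, by Lemma \ref{local}. Hence
\begin{equation}\label{ballformula}
\B_rf(x)\leq5\sqrt V\,K_z\big(f\,\chi(U-\bar U)\big)(x),\qquad f\geq0 .
\end{equation}

\begin{Theorem}\label{Thballs}
For every $\phi\in(0,\pi/4]$ and $f\in L^1(X,\mu)$,
\begin{equation}\label{domination}
\sup_{r\leq r_{n_0}}\B_r|f|(x)\leq C\M_\phi|f|(x)\qquad\text{at every }x\in X .
\end{equation}
In particular, the maximal operator on the left is bounded in $L^p(X,\mu)$ for every $p>1$, and \eqref{balls} holds.
\end{Theorem}

\begin{proof}
Let $\theta_0=\tan\phi\leq1$, and consider the Fej\'er kernel
$$F(s)=\frac{1-\cos\theta_0s}{s^2}=\frac12\int_{-\theta_0}^{\theta_0}(\theta_0-|\theta|)e^{-i\theta s}d\theta .$$
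The numerators of $F(s)$ and $F(s-\pi/\theta_0)$ add up to $2$. Therefore
$$\chi(s)\leq\frac C{1+s^2}\leq C\big(F(s)+F(s-\pi/\theta_0)\big).$$
The last function is the Fourier transform of a bounded function supported in $[-\theta_0,\theta_0]$. Choose $z$ with $r=R_x(z)$ and $n(z)\geq n_0$. By \eqref{ballformula}, \eqref{osc} and Lemma \ref{local},
\begin{equation}\label{mainpart}
\B_r|f|(x)\leq C\sqrt V\int_{-\theta_0}^{\theta_0}\big|K_{z,\theta}|f|(x)\big|\,d\theta\leq C\M_\phi|f|(x)\,\sqrt V\int_\R e^{-\theta^2V/4}d\theta .
\end{equation}
This is \eqref{domination}, and the maximal inequality follows from Proposition \ref{sector}.

If $f\in L^p(X,\mu)$ and $g\in BUC(X)$, then
\begin{equation}\label{approx}
\limsup_{r\to0}\B_r(|f-f(x)|)(x)\leq C\M_\phi|f-g|(x)+|f(x)-g(x)| .
\end{equation}
Letting $g\to f$ in $L^p(X,\mu)$ we obtain \eqref{balls}.
\end{proof}

\subsection{Means over spheres}

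For a sphere the large values of $\theta$ cannot be discarded. We estimate them separately on each of the intervals $I_n=[1/\lambda_n,1/\lambda_{n+1})$, where $n(z)=n$. These intervals can be arbitrarily long on the logarithmic scale, so that a square function is needed again.

\begin{Lemma}\label{tail}
For every $p\in(1,2]$ there is $\delta>0$ such that, for all $n\geq1$ and $\theta\in\R$,
$$\Big\|\sup_{z\in I_n}|K_{z,\theta}f|\Big\|_p\leq C\,n(1+|\theta|)\,(1+\theta^2/4)^{-\delta n}\|f\|_p .$$
\end{Lemma}

\begin{proof}
Since $|K_{z,\theta}f|\leq\M_0|f|$, the left hand side defines a sublinear operator that is bounded in every $L^q$, $q>1$, uniformly in $n$ and $\theta$. By interpolation it is enough to treat $p=2$. Set
$$m=n(1+|\theta|),\qquad\eps=(1+\theta^2/4)^{-n/4},\qquad A_zf=K_{z,\theta}f-c_{z,\theta}K_zf .$$
By \eqref{char}, $|c_{z,\theta}K_zf|\leq\eps\M_0f$, so we only have to estimate $A_z$. We claim that for $z\in I_n$
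\begin{align}
\|A_zf\|_2&\leq C\eps\|f\|_2,&\|A_zf\|_2&\leq Cz^{-1/2}\|\LL^{1/2}f\|_2,\label{A1}\\
\|A_z\LL^{1/2}f\|_2&\leq Cmz^{1/2}\|f\|_2,&\|z\partial_zA_zf\|_2&\leq Cm\|f\|_2.\label{A2}
\end{align}
The first bound follows from Lemma \ref{L2} and \eqref{char}.

For the second, note that $A_zf(x)=K_z\big((f-K_zf(x))e^{-i\theta U}\big)(x)$. The Poincar\'e inequality for the Gaussian law \eqref{forward} gives
$$|A_zf|^2\leq\sum_j(1-a_j)K_z|D_jf|^2\leq\sum_jw_j^{-1}K_z|D_jf|^2,$$
and $K_z$ is bounded in $L^1$.

For the third, the term $c_{z,\theta}K_z$ is covered by Lemma \ref{freq}. The adjoint of the other term is $K_{z,\theta}^*g=K_z^*(e^{i\theta U}g)$. Differentiating its kernel and using Lemma \ref{adj}(i), we get
$$\sum_jw_j^{-1}|D_jK_{z,\theta}^*g|^2\leq(1+\theta^2)K_z^*(2U)K_z^*(|g|^2)\leq Cm^2K_z^*(|g|^2).$$
We integrate and pass to the dual estimate.

For the fourth, $z\partial_z\log Z_z=-\bar U$, so that
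$$z\partial_zK_{z,\theta}f=K_z\big(fe^{-i\theta U}(\bar U-(1+i\theta)U)\big).$$
Using this also with $f=1$ and with $\theta=0$, we find $|z\partial_zA_zf|\leq C(1+|\theta|)K_z(|f|(U+\bar U))$. Since $\bar U\leq C(n+\Gamma(x))$, Lemma \ref{adj}(i) gives
$$\|z\partial_zA_zf\|_2^2\leq C(1+|\theta|)^2\int|f|^2K_z^*\big((U+\bar U)^2\big)\,d\mu\leq Cm^2\|f\|_2^2 .$$

Let now $\Pi_l$ be the spectral projection of $\LL$ on $[2^l,2^{l+1})$, and let $J_k=I_n\cap[2^k,2^{k+1})$, for $k,l\in\mathbb Z$. If $g=\Pi_lf$ and $z\in J_k$, the first three bounds in \eqref{A1}--\eqref{A2} yield
$$\|A_zg\|_2\leq C\min\{\eps,\,m2^{-|k-l|/2}\}\|g\|_2\leq C(\eps m)^{1/2}2^{-|k-l|/4}\|g\|_2 .$$
For any $z_0\in J_k$ we have pointwise
$$\sup_{z\in J_k}|A_zg|^2\leq|A_{z_0}g|^2+2\int_{J_k}|A_zg|\,|z\partial_zA_zg|\frac{dz}z.$$
With the fourth bound, this gives $\|\sup_{J_k}|A_zg|\|_2\leq Cm\eps^{1/4}2^{-|k-l|/8}\|g\|_2$. Since $A_z1=0$, we conclude that
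$$\Big\|\sup_{z\in I_n}|A_zf|\Big\|_2^2\leq Cm^2\eps^{1/2}\sum_k\Big(\sum_l2^{-|k-l|/8}\|\Pi_lf\|_2\Big)^2\leq Cm^2\eps^{1/2}\|f\|_2^2 .\qedhere$$
\end{proof}

Set $W(x)=1+\sup_j\xi_j^2/j$. By the Borel--Cantelli lemma, $W$ is finite $\mu$-a.e.

\begin{Theorem}\label{Thspheres}
For every $p\in(1,2]$ there is $\bar r>0$ with the following property. To each nonnegative Borel function $f\in L^p(X,\mu)$ there corresponds a Borel function $f^*$ such that $\|f^*\|_p\leq C\|f\|_p$ and
$$\sup_{r\leq\bar r}\Sp_rf(x)\leq W(x)^{1/2}f^*(x)\qquad\text{whenever }W(x)<\infty.$$
Consequently \eqref{spheres} holds.
\end{Theorem}

\begin{proof}
Let $\phi$ be given by Proposition \ref{sector} and let $\theta_0=\tan\phi$. By Lemma \ref{tail}, there is $n_1\geq n_0$ such that
$$\mathcal Tf=\sum_{n\geq n_1}n\int_{|\theta|>\theta_0}\sup_{z\in I_n}|K_{z,\theta}f|\,d\theta$$
satisfies $\|\mathcal Tf\|_p\leq C\|f\|_p$. We take $\bar r=r_{n_1}$.

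Assume first that $f\in BUC(X)$. For $x\in X$ and $r\leq\bar r$, choose $z$ with $r=R_x(z)$ and $n=n(z)\geq n_1$. By Theorem \ref{DLT}, the image of the measure $f(y)K_z(x,dy)$ under $U$ has the continuous density
$$\Theta^f(s)=\frac{2e^{-s}}{zZ_z(x)}\int f\,d\sigma^{G_x}_{2s/z},$$
and its Fourier transform is $\theta\mapsto K_{z,\theta}f(x)$. Thus $\Sp_rf(x)=\Theta^f(\bar U)/\Theta(\bar U)$. Fourier inversion and Lemma \ref{local} give
$$\Sp_rf(x)\leq\frac{3\sqrt V}{2\pi}\int_\R|K_{z,\theta}f(x)|\,d\theta .$$
The region $|\theta|\leq\theta_0$ contributes at most $C\M_\phi f(x)$, as in \eqref{mainpart}. By \eqref{L}, we have $w_{n+i}\leq2^{-\lfloor(i-1)/N\rfloor}$ for $i\geq1$. Hence
$$V\leq\sum_ja_j+\Gamma(x)\leq n+4N+W(x)\sum_jj\min\{1,w_j\}\leq Cn^2W(x).$$
So the region $|\theta|>\theta_0$ contributes at most $CW(x)^{1/2}\mathcal Tf(x)$, and we can take $f^*=C(\M_\phi f+\mathcal Tf)$.

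A lower semicontinuous $f\geq0$ is the limit of an increasing sequence of nonnegative functions $f_k\in BUC(X)$. In this case we take $f^*=\liminf_kf_k^*$ and use Fatou's lemma. For a general Borel $f\geq0$, the outer regularity of $\mu$ provides lower semicontinuous functions $g_k$ with $g_k\geq f$ everywhere and $\|g_k\|_p\to\|f\|_p$. We take $f^*=\liminf_kg_k^*$.

Finally, \eqref{approx} holds $\mu$-a.e. with $\Sp_r$ in place of $\B_r$ and $W^{1/2}|f-g|^*$ in place of $C\M_\phi|f-g|$. This proves \eqref{spheres} for $p\leq2$, and therefore for all $p>1$.
\end{proof}

Applied to a characteristic function, the theorem shows that a $\mu$-negligible Borel set has surface measure zero on \emph{all} the spheres of radius at most $\bar r$ centered at $x$, for $\mu$-a.e. $x$.

\subsection{Lebesgue points and traces}

\begin{Theorem}\label{Thqe}
Let $1<p<\infty$ and $f\in W^{1,p}(X,\mu)$. Then
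\begin{equation}\label{cap}
C_p\Big(\Big\{x:\ \sup_{r\leq r_{n_0}}\B_r|f|(x)>t\Big\}\Big)\leq\frac Ct\|f\|_{1,p},\qquad t>0,
\end{equation}
and \eqref{qe} holds.
\end{Theorem}

\begin{proof}
Let $\phi$ be given by Proposition \ref{sector}, and let $\{\zeta_i\}$ be a dense sequence in the sector $|\arg\zeta|\leq\phi$. Let $f$ be cylindrical. Then
$$D_jK_\zeta f=\frac{\zeta\lambda_j}{1+\zeta\lambda_j}\,K_\zeta D_jf .$$
For real $\zeta$ this follows from \eqref{forward}, and it extends to $\re\zeta>0$ by analyticity. The factor has modulus at most $1$. Therefore
$$|D_HK_\zeta f|_H^p\leq\Big(\sum_j|K_\zeta D_jf|^2\Big)^{p/2}\leq C\,\E\Big|K_\zeta\Big(\sum_j\gamma_jD_jf\Big)\Big|^p .$$
Applying Proposition \ref{sector} to $\sum_j\gamma_jD_jf$ and taking the expectation, we get
$$\big\|\sup\nolimits_i|D_HK_{\zeta_i}f|_H\big\|_p\leq C\|f\|_{1,p}.$$
It follows that $\|\max_{i\leq k}|K_{\zeta_i}f|\|_{1,p}\leq C\|f\|_{1,p}$ for every $k$. Since $W^{1,p}(X,\mu)$ is reflexive, this estimate extends to all $f\in W^{1,p}(X,\mu)$, and it is preserved as $k\to\infty$. Applying it to $|f|$ we obtain $\|\M_\phi|f|\|_{1,p}\leq C\|f\|_{1,p}$. The set $\{\M_\phi|f|>t\}$ is open, so its capacity is at most $Ct^{-1}\|f\|_{1,p}$. Now \eqref{cap} follows from \eqref{domination}.

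Choose cylindrical functions $f_k$ such that $\|f-f_k\|_{1,p}\leq4^{-k}$ and $f_k\to\tilde f$, $C_p$-q.e. The sets $O_k=\{\M_\phi|f-f_k|>2^{-k}\}$ have capacity at most $C2^{-k}$. So quasi every $x$ belongs to only finitely many of them. For such $x$ and for large $k$,
$$\limsup_{r\to0}\B_r(|f-\tilde f(x)|)(x)\leq C2^{-k}+|f_k(x)-\tilde f(x)|,$$
and \eqref{qe} follows.
\end{proof}

Together with Theorem \ref{DLT}, this gives a pointwise description of traces.

\begin{Corollary}\label{traces}
Let $p$ and $G$ be as in Theorem \ref{DLT}, and let $f\in W^{1,p}(X,\mu)$. For every $t\in\R$, the trace of $f$ on $G^{-1}(t)$ is given by
$$f_{|G^{-1}(t)}(x)=\lim_{r\to0}\frac1{\mu(B(x,r))}\int_{B(x,r)}f\,d\mu,\qquad\sigma_t^G\text{-a.e. }x .$$
\end{Corollary}

\begin{Remark}\rm
Sobolev spaces and surface measures are defined through the Cameron--Martin space, whereas \eqref{L} depends on the norm of $X$, which we are free to weaken. Let $Y$ be any separable Banach space with a nondegenerate centered Gaussian measure. Let $\hat v_j\in Y^*$ be the functionals associated with an orthonormal basis of its Cameron--Martin space. Choose $\lambda_j>0$ with $\lambda_{j+1}\leq\lambda_j/2$ and $\sum\lambda_j\|\hat v_j\|^2<\infty$. The map $Jy=(\sqrt{\lambda_j}\,\hat v_j(y))_j$ is continuous from $Y$ to $\ell^2$, and the image measure satisfies \eqref{L}. Composition with $J$ identifies the Sobolev spaces, and taking preimages under $J$ does not increase capacities. So Theorem \ref{Thqe} and Corollary \ref{traces} hold in every such $Y$, for the balls of the continuous Hilbert seminorm $\|J\cdot\|$.
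\end{Remark}

\subsection{Dependence on $Q$, and the characterization}\label{necessity}

We now drop assumption \eqref{L}.

\begin{Theorem}\label{counter}
Assume that \eqref{L} fails, and let $\eps>0$. There are a Borel set $E$ and a function $f\in\bigcap_{1<p<\infty}W^{1,p}(X,\mu)$ such that $f\geq\one_E$, $\mu(\{f>0\})<\eps$, and
$$\limsup_{r\to0}\frac{\mu(E\cap B(x,r))}{\mu(B(x,r))}=1,\qquad\mu\text{-a.e. }x\in X .$$
\end{Theorem}

\begin{proof}
Let $m\geq n_0$. There is $i$ such that $\lambda_{i+2m}>\lambda_i/2$. With $z=2/\lambda_i$ we have $w_j\in[1,2]$ for $i\leq j\leq i+2m$. Set
$$J=\{i+1,\dots,i+m\},\qquad I=\N\setminus J,\qquad Y(x)=\frac1m\sum_{j\in J}\xi_j^2,\qquad g=\one_{\{Y>5/6\}}.$$
Then $n_I\geq m$, and $b_j\geq2/9$ for $j\in J$.

If $x$ has law $\mu$ and $y$ is given by \eqref{forward}, the $\eta_j$ are independent centered Gaussian variables with variances $1-b_j$. For $j\in J$ these variances are at most $7/9<5/6$. Chebyshev's inequality and the Chernoff bound give, with absolute constants $C,c>0$,
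\begin{equation}\label{cheb}
\int K_zg\,d\mu\leq\frac Cm,\qquad\mu(\{Y>2\})\leq\frac2m,\qquad\mu(\{Y\leq8/9\})\leq e^{-cm}.
\end{equation}

Let $Y(x)\leq2$ and $r=R_x(z)$. Then $V_J\leq m\leq8V_I$, so that $V\leq9V_I$. Both $g(y)$ and $U_J$ are independent of $U_I$, whose density is at most $C_0V_I^{-1/2}$ by Lemma \ref{local}. Since $\int\chi\,ds=1$, formula \eqref{ballformula} yields
\begin{equation}\label{compare}
\B_rg(x)\leq5\sqrt V\,\E\big[g(y)\,\chi(U_I+U_J-\bar U)\big]\leq15C_0\,K_zg(x).
\end{equation}

We make this construction with $m=k^4$, for all $k\geq k_0$, and call $z_k,Y_k,g_k$ the resulting objects. Since $n(z_k)\geq k^4$, we have $z_k\to\infty$, and hence $R_x(z_k)\to0$ for every $x$. By \eqref{cheb} and the Borel--Cantelli lemma, $\mu$-a.e. $x$ satisfies $Y_k(x)\leq2$ and $K_{z_k}g_k(x)\leq1/k$ for all large $k$. By \eqref{compare}, $\B_{R_x(z_k)}g_k(x)\to0$ for such $x$. So the set
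$$E=\bigcup_{k\geq k_0}\{Y_k\leq5/6\}$$
has upper density $1$ at $\mu$-a.e. point.

Let $\kappa:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,5/6]$ and to $0$ on $[8/9,\infty)$. Set $f=\sum_{k\geq k_0}\kappa(Y_k)\geq\one_E$. Since $|D_HY_k|_H^2=4Y_k/k^4$, the last bound in \eqref{cheb} gives $\|\kappa(Y_k)\|_{1,p}\leq Ce^{-ck^4/p}$. Hence $f\in W^{1,p}(X,\mu)$ for every $p$. Finally, $\mu(\{f>0\})\leq\sum_{k\geq k_0}e^{-ck^4}<\eps$ if $k_0$ is large.
\end{proof}

\begin{Theorem}\label{main}
For a nondegenerate centered Gaussian measure on an infinite dimensional separable Hilbert space, the statements \eqref{L}, \eqref{density}, \eqref{balls}, \eqref{spheres} and \eqref{qe} are equivalent.
\end{Theorem}

\begin{proof}
Condition \eqref{L} implies \eqref{spheres} and \eqref{qe}, by Theorems \ref{Thspheres} and \ref{Thqe}. By \eqref{polar}, \eqref{spheres} implies \eqref{balls}, which contains \eqref{density}. If \eqref{L} fails, take $E$ and $f$ from Theorem \ref{counter} with $\eps=1/2$. On a set of positive measure we have $\tilde f=\one_E=0$ and $\limsup_{r\to0}\B_rf\geq\limsup_{r\to0}\B_r\one_E=1$. So both \eqref{density} and \eqref{qe} fail.
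\end{proof}

\appendix
\section{The norm of a complex Gaussian kernel}

Let $\nu$ be the standard Gaussian measure on $\R$. For $w=u+iv$ with $u>0$, and for $\alpha\in\mathbb C$, define
$$T_{w,\alpha}f(\xi)=e^{\alpha\xi^2/2}\int_\R e^{-w(\xi-\eta)^2/2}f(\eta)\,\nu(d\eta),\qquad\Lambda=u+\frac14-\Big(u+\frac12\Big)\re\alpha .$$

\begin{Lemma}\label{gauss}
If $\Lambda>0$, the norm of $T_{w,\alpha}$ in $L^2(\R,\nu)$ satisfies
$$\|T_{w,\alpha}\|^2\leq\frac1{\sqrt\Lambda+\sqrt{\Lambda+|w|^2}}.$$
In particular, $\|T_{w,\alpha}\|^2\leq1/\max\{1,|w|\}$ if $\Lambda\geq1/4$.
\end{Lemma}

\begin{proof}
We transfer the operator to $L^2(\R,d\xi)$ through the isometry $f\mapsto(2\pi)^{-1/4}e^{-\xi^2/4}f$, and we discard factors of modulus one that depend only on $\xi$ or only on $\eta$. The resulting operator $T$ has kernel
$$(2\pi)^{-1/2}\exp\big(-A\xi^2/2-B\eta^2/2+w\xi\eta\big),\qquad A=u+\tfrac12-\re\alpha,\quad B=u+\tfrac12 .$$
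We have $AB-u^2=\Lambda$, so $A>0$. Integrating in $\xi$, we see that the modulus of the kernel of $T^*T$ is
$$k(\eta,\eta')=\frac1{2\sqrt{\pi A}}\exp\Big(-\frac{s^2}4(\eta+\eta')^2-\frac{t^2}4(\eta-\eta')^2\Big),\qquad s=\sqrt{\frac\Lambda A},\quad t=\sqrt{\frac{\Lambda+|w|^2}A}.$$
Another Gaussian integration gives
$$\int_\R k(\eta,\eta')\,e^{-st\eta'^2/2}d\eta'=\frac{e^{-st\eta^2/2}}{\sqrt A\,(s+t)} .$$
Schur's test yields $\|T^*T\|\leq1/(\sqrt A\,(s+t))$, which is the statement.
\end{proof}

\end{document}
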